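\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{setup}[theorem]{Set-up}
\numberwithin{equation}{section}

\newcommand{\bD}{\mathbb{D}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\ddb}{\partial_t\partial_{\bar t}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title[Kobayashi pseudo-distance and birational type]{The Kobayashi pseudo-distance and birational type in smooth projective families}
\author{Claude}
\date{Autonomous unpublished manuscript}

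\begin{abstract}
We prove an analytic, pointwise form of Campana's isotriviality conjecture. In a smooth projective family of varieties with good minimal models, over any complex manifold, two fibers are birational whenever their base points are at Kobayashi distance zero. For uniruled fibers the same holds for the rational quotients. Over an algebraic base we construct an everywhere defined birational moduli map, and show that it is distance decreasing and satisfies the big Picard theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Two conjectures of Campana describe special varieties. The first says that smooth families over them do not vary. Building on \cite{VZ03}, \cite{PS17} and \cite{CP19}, Taji \cite{Taj23} proved it in birational form for fibers with good minimal models. The second says that special varieties are exactly those whose Kobayashi pseudo-distance $d_V$ vanishes \cite{Cam04}. Together they predict that $d_V$ detects birational variation. This prediction cannot at present be deduced from Taji's theorem, because the implication from $d_V\equiv 0$ to specialness is a form of Lang's conjecture.

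We prove the prediction directly, for each pair of points separately, and we also allow uniruled fibers. We work over $\mathbb C$, and all families have connected fibers. For a smooth projective family $f:U\to V$ we denote by $R_v$ a smooth projective model of the \emph{rational quotient} of $U_v$, that is, of the base of its maximal rationally connected (MRC) fibration. Thus $R_v$ is birational to $U_v$ when $U_v$ is not uniruled. The dimension $r$ of $R_v$ does not depend on $v$ (Lemma~\ref{lem:mrc}).

\begin{theorem}[isotriviality at Kobayashi distance zero]\label{thm:main}
Let $f:U\to V$ be a smooth projective family over a connected complex manifold, and assume that the $R_v$ have good minimal models. If $d_V(a,b)=0$, then $R_a$ and $R_b$ are birational. In particular, if the fibers have good minimal models, then $U_a$ and $U_b$ are birational.
\end{theorem}

The assumption holds if $r\le 3$ or if the $R_v$ are of general type. A proof that it always holds has recently been announced, see \cite{Ab26}; we do not use this. The fibers need not be isomorphic, as one sees by blowing up an abelian surface $A$ at $0$ and at a point moving in $A\setminus\{0\}$.

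Theorem~\ref{thm:main} follows from a more precise result over algebraic bases. A family is \emph{birationally isotrivial} if it becomes birational to a product after a generically finite base change.

\begin{theorem}[a hyperbolic birational moduli map]\label{thm:moduli}
Let $f:U\to V$ be a smooth projective family over a normal quasi-projective variety. Assume that $R_v$ has a good minimal model for a Zariski dense set of $v$. Then there are a projective variety $M$, a Zariski open subset $M^\circ$ and a dominant morphism $\mu:V\to M^\circ$ with the following properties.
\begin{enumerate}
\item If $\mu(a)=\mu(b)$, then $R_a$ and $R_b$ are birational. A curve in $V$ is contracted by $\mu$ if and only if the family of rational quotients is birationally isotrivial over it.
\item There is a continuous Hermitian metric on $M^\circ$ whose distance $\delta$ satisfies
\[
\delta\big(\mu(a),\mu(b)\big)\le d_V(a,b)\qquad\text{for all } a,b\in V.
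\]
\item For every holomorphic map $\gamma:\bD^*\to V$ from the punctured disc, $\mu\circ\gamma$ extends to a holomorphic map $\bD\to M$.
\end{enumerate}
\end{theorem}

By (1), $\dim M$ is the variation of the family of rational quotients. For non-uniruled fibers it is $\Var(f)$.

\begin{corollary}\label{cor:main}
In the setting of Theorem~\ref{thm:moduli}, every entire curve in $V$ lies in a fiber of $\mu$. So if $V$ contains a Zariski dense entire curve, all $R_v$ are birational. If $a$ lies on no curve over which the rational quotients are birationally isotrivial, then $d_V(a,b)>0$ for every $b\ne a$.
\end{corollary}

The usual route to such statements is to build a negatively curved metric on $V$ from Viehweg--Zuo sheaves. For non-minimal fibers that metric degenerates along a locus which is hard to control. We use the Viehweg--Zuo construction only to bound the curvature of a direct image from above. Assume that $m\ge2$ and that $h^0(R_v,\omega_{R_v}^m)$ is positive and independent of $v$. By Lemma~\ref{lem:descent} and Grauert's theorem,
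\begin{equation}\label{eq:E}
\sE:=f_*\Sym^m\Omega^r_{U/V}
\end{equation}
is then a vector bundle with fibers $H^0(R_v,\omega^m_{R_v})$, compatible with base change. For $s$ in such a fiber put $N(s):=\int_{R_v}|s|^{2/m}$.

\begin{theorem}[Schwarz lemma for rational quotients]\label{thm:schwarz}
Let $f$ be a smooth projective family over a normal quasi-projective variety $V$, and let $m$ be as above. For every holomorphic map $\gamma:\bD\to V$ and every holomorphic section $s\not\equiv0$ of $\gamma^*\sE$, the function
\[
\log N(s(t))-r^2(r+2)^2\log(1-|t|^2)
\]
is subharmonic.
\end{theorem}

This is proved in Section~\ref{sec:hodge}, without minimal models. In Section~\ref{sec:moduli} we show that $\det\sE$ defines the map $\mu$, and that its powers have enough bounded sections. The two results are combined in Section~\ref{sec:base}.

\subsection{Notes on previously known results}
For canonically polarized fibers, Brody hyperbolicity of moduli is due to Viehweg and Zuo \cite{VZ03}, and Kobayashi hyperbolicity to To and Yeung \cite{TY15}. Popa, Taji and Wu \cite{PTW19} treated entire curves for maximally varying families of general type. Deng \cite{Den22} proved pseudo-Kobayashi hyperbolicity for maximal variation and semi-ample canonical bundle. He also proved Kobayashi hyperbolicity for effectively parametrized families of minimal manifolds of general type. Picard theorems for polarized manifolds are in \cite{DLSZ}. The closest result to Theorem~\ref{thm:main} is \cite{Den19}, where isotriviality over bases with $d_V\equiv0$ is shown for canonically polarized and for polarized Calabi--Yau fibers.

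Several ideas below are borrowed. The cyclic covers and iterated Kodaira--Spencer classes are those of \cite{VZ03}, in the functorial form of \cite[Sect.~2]{Taj23}. Weighted sums of their norms go back to \cite{TY15}, and $L^{2/m}$ norms were brought to this problem in \cite{Den22}. The metric on $\det\sE$ comes from Viehweg's fiber product trick and appears in \cite{Ber13}.

Theorem~\ref{thm:main} is the analytic counterpart of \cite[Thm.~1.1]{Taj23} and does not formally imply it. We also do not settle the conjecture of \cite{LSZ21} on the fundamental group of the base.

\section{Iterated Kodaira--Spencer classes and a Schwarz lemma}\label{sec:hodge}

In this section we prove Theorem~\ref{thm:schwarz}. We may assume that $r\ge1$. By Lemma~\ref{lem:mrc}, $N$ is continuous on the total space $E$ of $\sE$. After rescaling, $\gamma$ is defined near the closed disc. Replacing $V$ by a resolution of the Zariski closure of its image, we may assume that $V$ is smooth and that $\gamma$ has Zariski dense image. Let $n$ be the relative dimension of $f$.

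\subsection{Hodge theoretic setup}

\begin{setup}\label{setup:cover}
Let $\sK\subseteq\Omega^r_{U/V}$ be the saturation of the sheaf of relative top forms on the rational quotients. It is invertible, and we write $\iota\in H^0(\Omega^r_{U/V}\otimes\sK^{-1})$ for the inclusion. Local sections of $\sE$ are sections of $\sK^m$, so $\sK^m$ has a tautological section on $U\times_VE$. Let $\pi:W\to U\times_VE$ be a resolution of the cover obtained by taking its $m$-th root $z\in H^0(W,\pi^*\sK)$, and put
\[
\eta:=z\cdot\pi^*\iota\in H^0(W,\Omega^r_{W/E}).
\]
Fix K\"ahler forms $\omega$ on $U$ and $\omega_W\ge\pi^*\omega$ on $W$. Fix also a smooth model $\bar R$, projective over $V$, of the relative rational quotient.

Choose a dense Zariski open set $E^\circ\subset E$, disjoint from the zero section, over which $W\to E$ is smooth. Shrink it so that over its image $\bar R\to V$ is smooth with fibers birational to $R_v$. The groups $H^r(W_s,\mathbb C)$, $s\in E^\circ$, form a variation of Hodge structure with Higgs field $\theta$. By the Lefschetz decomposition, the $L^2$ norm $\|\cdot\|$ of harmonic forms is a Hodge metric on it. Integrating $\omega_W^{n-r}$ along the fibers of $W_s\dashrightarrow R_v$, and shrinking $E^\circ$ again, we get
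\begin{equation}\label{eq:norm}
\|\eta\|^2=c\,N(s)
\end{equation}
on $E^\circ$, for a constant $c>0$.
\end{setup}

We call a local holomorphic section $s$ of $\gamma^*\sE$ \emph{general} if it meets $\gamma^*E^\circ$. It then lies in $\gamma^*E^\circ$ outside a discrete set. There we have holomorphic sections $\eta_k:=\theta_{\partial_t}^k(\eta)$ of the Hodge bundles of type $(r-k,k)$, for $0\le k\le r$.

\begin{lemma}\label{lem:bound}
The class $\eta_k(t)$ depends only on the point $(t,s(t))\in\gamma^*E^\circ$. There is a constant $C_0$, depending on $\gamma$, such that $\|\eta_k\|\le C_0\|\eta_0\|$ on $\gamma^*E^\circ$.
\end{lemma}

\begin{proof}
Let $U_\bD$ be the pullback of $U$ by $\gamma$, and consider the sequences
\[
0\to\Omega^{j-1}_{U_\bD/\bD}\otimes dt\to\Omega^j_{U_\bD}\to\Omega^j_{U_\bD/\bD}\to0,
\]
twisted by $\sK^{-1}$. Pullback by $\pi$ followed by multiplication by $z$ maps them to the untwisted sequences of the family $W_{s(t)}$. The connecting maps of the former are contraction with the Kodaira--Spencer class of $U_\bD$, and those of the latter are $\theta$. Let $A_t$ be a Dolbeault representative of the Kodaira--Spencer class that depends smoothly on $t\in\overline\bD$. Then, up to a universal constant, $\eta_k$ is represented by $z\cdot\pi^*(A_t^k\lrcorner\,\iota)$. This proves the first assertion.

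Fix a smooth metric on $\sK$. By homogeneity and compactness, $|z|^2\le C\,N(s)$ on $W_s$. Since $\omega_W\ge\pi^*\omega$, the squared pointwise norm of our representative is at most $C'N(s)$. The volume of $W_s$ is constant, and the harmonic representative has the least $L^2$ norm. Now use \eqref{eq:norm}.
\end{proof}

Put $\phi:=(1-|t|^2)^{-2}$, so that $\ddb\log\phi=2\phi$. Put $K:=(r+1)^2$ and $b_k:=K-k^2$. On $\gamma^*E^\circ$ define
\[
Q:=\sum_{k=0}^r\frac{\|\eta_k\|^2}{b_1\cdots b_k\,\phi^k},\qquad \Psi:=\log\frac{Q}{\|\eta_0\|^2}\ge0 .
\]

\begin{lemma}\label{lem:diff}
Along every general section, $\ddb\log Q\ge\phi\,(1-Ke^{-\Psi})$ in the sense of distributions.
\end{lemma}

\begin{proof}
Let $l$ be the largest index with $\eta_l\not\equiv0$. Put $a_k:=\|\eta_k\|^2/\|\eta_{k-1}\|^2$ for $1\le k\le l$, and $a_0=a_{l+1}=0$. Since $\langle\theta^*\eta_k,\eta_{k-1}\rangle=\|\eta_k\|^2$, Griffiths' curvature formula \cite[Lem.~7.18]{Sch73} and the Cauchy--Schwarz inequality give
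\begin{equation}\label{eq:griffiths}
\ddb\log\|\eta_k\|^2\ \ge\ \frac{\|\theta^*\eta_k\|^2-\|\theta\eta_k\|^2}{\|\eta_k\|^2}\ \ge\ a_k-a_{k+1}
\end{equation}
outside a discrete set. Let $w_k$ be the $k$-th summand of $Q$ divided by $Q$. Convexity of $\log\sum e^{x_k}$ gives
\[
\ddb\log Q\ge\sum_{k=0}^l w_k(a_k-a_{k+1}-2k\phi)=\sum_{k=1}^l(w_k-w_{k-1})a_k-2\phi\sum_{k=1}^l kw_k .
\]
We have $a_k=b_k\phi\,w_k/w_{k-1}$, and hence $(w_k-w_{k-1})a_k\ge b_k\phi\,(w_k-w_{k-1})$. Also $b_k-b_{k+1}=2k+1$ and $b_l\ge2l+1$. So the right side is at least
\[
\phi\Big(\sum_{k\ge1}w_k-b_1w_0\Big)=\phi\,(1-Kw_0),
\]
and $w_0=e^{-\Psi}$. This lower bound is locally bounded, and $\log Q$ is locally bounded above by Lemma~\ref{lem:bound}. The inequality therefore extends across the discrete set.
\end{proof}

\subsection{The maximum principle}
We write $\Av_D$ for the mean value over a disc $D$.

\begin{lemma}\label{lem:OT}
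Let $(t_0,s_0)\in\gamma^*E^\circ$ and let $D\subset\bD$ be a disc centered at $t_0$. There is a section $s$ of $\gamma^*\sE$ over $D$ with $s(t_0)=s_0$ and $\Av_D\log N(s)\le\log N(s_0)$.
\end{lemma}

\begin{proof}
Let $R'$ be a resolution of the main component of $\bar R\times_VD$ that changes nothing near the smooth fiber over $t_0$. We use the $L^{2/m}$ extension theorem of Berndtsson and P\u aun with the optimal constant \cite[\S\S28--29]{HPS18}. It says that $s_0$ extends to a section $s$ of $\omega^m_{R'/D}$ with $\Av_DN(s)\le N(s_0)$.

The pullback of $s\otimes dt^m$ under the meromorphic map $U_D\dashrightarrow R'$ is a holomorphic section of $\Sym^m\Omega^{r+1}_{U_D}$. It lies in the subbundle $\Sym^m(\Omega^r_{U_D/D}\otimes dt)$, so $s$ is a section of $\gamma^*\sE$. Jensen's inequality finishes the proof.
\end{proof}

\begin{proposition}\label{prop:max}
We have $\Psi\le\log K$ on $\gamma^*E^\circ$.
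\end{proposition}

\begin{proof}
By Lemma~\ref{lem:bound}, $\beta:=\sup\Psi$ is finite and $\Psi\to0$ uniformly as $|t|\to1$. Suppose that $\alpha:=1-Ke^{-\beta}>0$. The supremum need not be attained, so we argue with mean values.

Choose $(t_0,s_0)$ with $\Psi(t_0,s_0)\ge\beta-\varepsilon$, where $0<\varepsilon<\beta/2$. All such $t_0$ lie in one compact subset of $\bD$. For $\rho$ small enough, independently of $\varepsilon$, we thus have $1\le\phi\le C_1$ on the disc $D$ of radius $\rho$ about $t_0$. Take $s$ as in Lemma~\ref{lem:OT}. It is general, and we put $q:=\Av_D(\beta-\Psi)\ge0$, computed along $s$. By \eqref{eq:norm},
\[
\Av_D\log Q-\log Q(t_0)\le\Av_D\Psi-\Psi(t_0,s_0)\le\varepsilon-q .
\]
On the other hand, Lemma~\ref{lem:diff} gives $\ddb\log Q\ge\alpha-C_1K(\beta-\Psi)$. Let $G(x):=|x|^2-1-\log|x|^2$. This function is non-negative and square integrable on the unit disc, with mean $1/2$. Green's formula and the Cauchy--Schwarz inequality give
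\begin{align*}
\Av_D\log Q-\log Q(t_0)&\ge\rho^2\Av_D\Big(G\big(\tfrac{t-t_0}{\rho}\big)\big(\alpha-C_1K(\beta-\Psi)\big)\Big)\\
&\ge\tfrac12\alpha\rho^2-C_2\rho^2\sqrt q ,
\end{align*}
where we used $0\le\beta-\Psi\le\beta$, and $C_2$ does not depend on $\rho$ or $\varepsilon$. Therefore
\[
\varepsilon\ge\tfrac12\alpha\rho^2+q-C_2\rho^2\sqrt q\ge\tfrac12\alpha\rho^2-\tfrac14C_2^2\rho^4 .
\]
Fix $\rho$ so small that the right side is positive. Letting $\varepsilon\to0$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:schwarz}]
Proposition~\ref{prop:max} gives $a_1/(b_1\phi)\le K-1=b_1$. By \eqref{eq:norm} and \eqref{eq:griffiths} with $k=0$, every general section satisfies $\ddb\log N(s)\ge-b_1^2\phi$ outside a discrete set, and then everywhere, because $N(s)$ is continuous. As $b_1=r(r+2)$, this is the theorem for general sections.

Any section is a locally uniform limit of general ones $s+\varepsilon s'$. A locally uniform limit of log-subharmonic functions is log-subharmonic, so the theorem follows.
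\end{proof}

Now let $V$ again be normal, let $P$ be the rank of $\sE$, and put $\lambda:=\det\sE$. Define a metric $h$ on $\lambda$ by
\begin{equation}\label{eq:h}
|s_1\wedge\dots\wedge s_P|_h^{2/m}:=\int_{R_v^P}\big|\det\big(s_i(x_j)\big)\big|^{2/m}.
\end{equation}

\begin{corollary}\label{cor:det}
The metric $h$ is continuous. There is $A>0$ such that $\log|e|_h^2-kA\log(1-|t|^2)$ is subharmonic for every $\gamma:\bD\to V$, every $k\ge1$ and every holomorphic section $e\not\equiv0$ of $\gamma^*\lambda^k$.
\end{corollary}

\begin{proof}
The $P$-th fiber power of $f$ has rational quotients $R_v^P$, and its bundle \eqref{eq:E} is $\sE^{\otimes P}$. The right side of \eqref{eq:h} is its function $N$, restricted to $\lambda\subset\sE^{\otimes P}$. Apply Theorem~\ref{thm:schwarz} to a frame of $\gamma^*\lambda$.
\end{proof}

\section{A birational moduli map}\label{sec:moduli}

We now work in the setting of Theorem~\ref{thm:moduli}, with $r\ge1$. The rational quotients need not form a smooth projective family. We first show that their minimal models still do not degenerate over $V$.

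\subsection{Connection to the minimal model program}
We use two facts from \cite[Sects.~2.1 and 4.4]{Kol23}.
\begin{itemize}
\item A family of pairs over a smooth $d$-fold is locally stable near the fiber over $b$ if and only if it is semi-log canonical there after adding the pullbacks of $d$ smooth divisors meeting transversally at $b$. Such a family is flat with semi-log canonical fibers.
\item A locally stable family over a smooth curve with canonical generic fiber has canonical total space.
\end{itemize}

\begin{setup}\label{setup:model}
Let $\bar V$ be a projective compactification of $V$, and apply semistable reduction \cite[Thm.~2.7]{ALT18} to the relative rational quotient. This gives an alteration $\sigma:B\to\bar V$ and a morphism $X\to B$ of smooth projective varieties, birational to the pulled back family. In local coordinates it is given by
\begin{equation}\label{eq:ss}
t_j=\prod_{i\in I_j}x_i ,
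\end{equation}
with disjoint sets $I_j$. It is smooth outside a simple normal crossing divisor $D\subset B$ whose preimage has simple normal crossings.

By \cite[Thm.~1.2]{HMX18} and \cite[Thm.~2.12]{HX13}, $X$ has a good minimal model $g:Y\to B$, since one smooth fiber has one. By the first fact above, $g$ is locally stable. Let $m\ge2$ be sufficiently divisible, so that in particular $\omega^{[m]}_{Y/B}$ is invertible and relatively generated. Put
\[
\bar\sE:=g_*\omega_{Y/B}^{[m]},\qquad\bar\lambda:=\det\bar\sE,\qquad B_V:=\sigma^{-1}(V).
\]
\end{setup}

The sheaf $\bar\sE$ is locally free and commutes with base change. We recall the argument from \cite{Fuj16}. If $T$ is a general smooth curve through $b\in B$, then $Y_T$ is canonical, so $R^1g_{T*}\omega^{[m]}_{Y_T/T}$ is torsion free by Koll\'ar's theorem. Hence $h^0(Y_b,\omega_{Y_b}^{[m]})$ takes its generic value.

\begin{proposition}\label{prop:fibers}
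For every $b\in B_V$ the fiber $Y_b$ has canonical singularities and is birational to $R_{\sigma(b)}$. Consequently $\sE$ is a vector bundle as in \eqref{eq:E}, and $\sigma^*\sE=\bar\sE|_{B_V}$.
\end{proposition}

\begin{proof}
Put $v:=\sigma(b)$. Let $T$ be a general smooth curve through $b$, with local parameter $t$. Lemma~\ref{lem:descent}, applied to $U_T$ and a resolution of $Y_T$, gives
\begin{equation}\label{eq:ident}
f_{T*}\Sym^m\Omega^r_{U_T/T}=g_{T*}\omega^{[m]}_{Y_T/T}
\end{equation}
near $b$. Let $s_1,\dots,s_P$ be a local basis. Their restrictions to $U_v$ are non-zero. By Lemma~\ref{lem:descent} they are regular $m$-canonical forms on $R_v$.

Lemma~\ref{lem:mrc} gives a model $R^0_T$ of $Y_T$ that is smooth over $T$. Choose a log resolution $Y'$ of $(Y_T,Y_b)$ on which its special fiber appears as a divisor $S$. Write $K_{Y'}+\Delta$ for the pullback of $K_{Y_T}+Y_b$. The forms $s_i\otimes(dt/t)^m$ generate $\sO(m(K_{Y'}+\Delta))$. They have poles of order exactly $m$ along $S$, with regular residues. Thus $S$ has coefficient one in $\Delta$, and $(\Delta-S)|_S\le0$.

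So $S$ is a connected component of the part of $\Delta$ with coefficient one. By the connectedness theorem \cite[Thm.~5.48]{KM98}, that part maps onto the connected fiber $Y_b$ with connected fibers. It therefore equals $S$. Hence $(Y_T,Y_b)$ is plt, and $Y_b$ is normal and birational to $S$. The inequality $(\Delta-S)|_S\le0$ says that $Y_b$ is canonical.

It follows that $h^0(R_v,\omega_{R_v}^m)=P$ for all $v$. By \eqref{eq:ident}, the generic identification of $\sigma^*\sE$ with $\bar\sE$ is an isomorphism in codimension one on $B_V$, and hence everywhere on $B_V$.
\end{proof}

\begin{lemma}\label{lem:curves}
Let $C\to B$ be a morphism from a smooth projective curve such that some fiber of $Y_C\to C$ is canonical. Then $\deg\bar\lambda|_C=0$ if and only if $Y_C\to C$ is birationally isotrivial. In that case all its fibers are canonical and birational to each other.
\end{lemma}

\begin{proof}
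The general fiber is canonical \cite{Kaw99}, so $Y_C$ is canonical. Suppose the family is not birationally isotrivial. Then some pluricanonical direct image has positive degree \cite[Thm.~1.1]{Kaw85}. By \cite[Thm.~3.1]{EV90} this forces $\bar\sE|_C$ to be ample.

Otherwise, after a finite base change, $Y_C$ is birational over $C$ to $F\times C$, where $F$ is a general fiber. Both varieties are canonical with relatively nef canonical class, so they are crepant birational. Thus $\bar\sE|_C$ is trivial. Moreover $(Y_C,Y_c)$ is crepant to the plt pair $(F\times C,F\times\{c\})$ for every $c$. So $Y_c$ is normal and crepant birational to $F$.
\end{proof}

The next result combines the projectivity of the moduli of stable pairs with the theorem of Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT25}. The latter says that the moduli part of an lc-trivial fibration with generically effective boundary is b-semi-ample.

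\begin{proposition}\label{prop:semiample}
For $m$ sufficiently divisible, $\bar\lambda$ is semi-ample.
\end{proposition}

\begin{proof}
Let $p:Z\to B$ be the relative canonical model of $Y$. Then $K_{Y/B}$ is $\mathbb Q$-linearly equivalent to the pullback of a $p$-ample $\mathbb Q$-divisor $L$, and $\bar\sE\cong p_*\sO(mL)$.

Fix $b\in B$, and let $H$ be a sum of $\dim B$ divisors meeting transversally at $b$. The pair $(Y,g^*H)$ is log canonical near $Y_b$. Apply the canonical bundle formula \cite{Amb04} to $Y\to Z$ on a high smooth model of $Z$. Choose a general member of the $\mathbb Q$-linear system of the semi-ample moduli part, and push it down with the discriminant. We obtain $\Gamma\ge0$ with $K_{Z/B}+\Gamma\sim_{\mathbb Q}L$ such that $(Z,\Gamma+p^*H)$ is log canonical near $Z_b$. So $(Z,\Gamma)$ is a stable family over a neighborhood $B'$ of $b$. Since $b$ is arbitrary, $p$ is flat with reduced $S_2$ fibers.

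Stable pairs with fixed invariants have a projective coarse moduli space \cite[Thm.~8.2]{Kol23}, on which the CM line bundle is ample \cite{PX17}. By the Knudsen--Mumford expansion, the determinant of the $m$-th log pluricanonical direct image is an ample $\mathbb Q$-line bundle there, for $m$ sufficiently divisible. Pulling back a section, we obtain $u\in H^0(B',\bar\lambda^k)$ with $u(b)\ne0$, for some $k>0$.

\begin{claim}\label{claim:extend}
The section $u$ extends to $B$.
\end{claim}

\noindent\emph{Proof of Claim~\ref{claim:extend}.}
It is enough to check this on a general curve germ $(T,0)$ transversal to a divisor in $B\setminus B'$. After a finite base change, the family over $T\setminus\{0\}$ has a stable extension $p^s:(Z^s,\Gamma^s)\to T$. Then $u$ is a regular section of the $k$-th power of $\det p^s_*\sO(m(K_{Z^s/T}+\Gamma^s))$.

Let $s$ be a section of this direct image. As $(Z^s,\Gamma^s+Z^s_0)$ is log canonical, $s\otimes(dt/t)^m$ has a pole of order at most $m$ along every divisor on every birational model. So $s$ is a regular relative $m$-canonical form at the generic points of $Z_0$, where $Z_T\to T$ is smooth. Since $\Gamma\ge0$ and $Z_T$ is $S_2$, $s$ is a section of $\sO(mL)|_{Z_T}$. The stable direct image is therefore a subsheaf of $\bar\sE|_T$ of full rank, and $u$ is regular. \qed

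\smallskip
Finitely many sets $B'$ cover $B$, and the argument applies at every point of each of them. So a single $m$ works.
\end{proof}

Let $\bar\sR:=\bigoplus_kH^0(B,\bar\lambda^k)$ and let $\bar\mu:B\to\bar M:=\Proj\bar\sR$ be the associated morphism, which has connected fibers. Applying Lemma~\ref{lem:curves} along chains of curves, we find:
\begin{quote}
$(*)$ If $Y_b$ is canonical and $\bar\mu(b')=\bar\mu(b)$, then $Y_{b'}$ is canonical and birational to $Y_b$.
\end{quote}

\subsection{Growth of the metric and descent to $V$}
Let $D_\infty$ be the union of those components of $D$ over which no fiber of $g$ is canonical. By Proposition~\ref{prop:fibers} it is disjoint from $B_V$. Put $\ell_\infty:=\max\{1,-\log\dist(\cdot,D_\infty)\}$, which is $1$ if $D_\infty$ is empty.

\begin{lemma}\label{lem:growth}
Let $h_0$ be a continuous metric on $\bar\lambda$. There is $C>0$ such that
\[
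C^{-1}h_0\le\sigma^*h\le C\ell_\infty^C\,h_0\quad\text{on }B_V .
\]
\end{lemma}

\begin{proof}
We work near a point $b\in B$, with a local basis $s_1,\dots,s_P$ of $\bar\sE$. Since $h$ is continuous, it is enough to prove the estimates on a dense open set.

The $s_i$ are linearly independent on the reduced fiber $Y_b$. So $\det(s_i(x_j))\ne0$ for some smooth points $x_1,\dots,x_P$ of $Y_b$. Integrating only near these points in \eqref{eq:h} gives the lower bound.

As $2/m\le1$, the integral in \eqref{eq:h} is at most $P!\prod_i N(s_i)$. We estimate $N(s)$, for $s=s_i$, in the finitely many unit polydiscs \eqref{eq:ss} covering $X_b$. On a fiber, eliminate one variable from each $I_j$. Each remaining variable of $I_j$ carries the measure $|dx_i/x_i|^2$ on a subset of $\{|t_j|<|x_i|<1\}$. It contributes at most a constant times $|\log|t_j||$.

Suppose that $\{t_j=0\}$ lies on a component $D'$ of $D$ that is not in $D_\infty$. Then $(Y,g^*D')$ is plt over the generic point of $D'$. So all but at most one of the components of the preimage of $D'$ in $X$ have positive discrepancy over $Y$, and $s$ vanishes along them. We may therefore choose the eliminated variable so that $s$ is divisible by every remaining variable of $I_j$. Each of these contributes $\int_{|x|<1}|x|^{2/m-2}<\infty$. Hence $N(s)\le C\ell_\infty^r$.
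\end{proof}

Put $\ell:=\max\{1,-\log\dist(\cdot,\bar V\setminus V)\}$. Let $\sR=\bigoplus\sR_k$ be the ring of sections $u\in H^0(V,\lambda^k)$ such that $|u|_h\le C\ell^C$ for some $C$. By the lower bound in Lemma~\ref{lem:growth}, $\sigma^*u$ has no poles on $B$. So $\sR\subseteq\bar\sR$.

\begin{proposition}\label{prop:descent}
The ring $\sR$ is finitely generated. It defines a morphism $\mu:V\to M:=\Proj\sR$ and a finite morphism $\nu:\bar M\to M$, with $\mu\circ\sigma=\nu\circ\bar\mu$ on $B_V$. For every $a\in V$,
\begin{equation}\label{eq:fiber}
\nu^{-1}(\mu(a))=\bar\mu\big(\sigma^{-1}(a)\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $u\in\bar\sR_k$. As $B_V\to V$ is proper and generically finite and $V$ is normal, $u$ satisfies its characteristic equation
\[
u^e+c_1u^{e-1}+\dots+c_e=0,\qquad c_j\in H^0(V,\lambda^{jk}).
\]
The roots at $a\in V$ are the values of $u$ on $\sigma^{-1}(a)$. Since $\ell_\infty\le C\,\ell\circ\sigma$, the upper bound in Lemma~\ref{lem:growth} shows that $c_j\in\sR$. Thus the finitely generated ring $\bar\sR$ is integral over $\sR$. By the Artin--Tate lemma $\sR$ is finitely generated. Integrality also shows that the elements of $\sR$ of positive degree have no common zero on $B$. This gives $\mu$ and $\nu$.

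The right side of \eqref{eq:fiber} is contained in the left side, so it is finite. Suppose that $y\in\nu^{-1}(\mu(a))$ does not belong to it. Choose $u$ vanishing on $\bar\mu(\sigma^{-1}(a))$ but not at $y$. Then all $c_j$ vanish at $a$, hence at $\nu(y)$. The equation gives $u(y)=0$, a contradiction.
\end{proof}

\section{Base spaces of smooth projective families}\label{sec:base}

\subsection{Proof of Theorem~\ref{thm:moduli}}
If $r=0$ we take $M$ to be a point. Otherwise let $\mu$ be as in Proposition~\ref{prop:descent}, and put $M^\circ:=M\setminus\nu(\bar\mu(D_\infty))$.

Let $a\in V$. By \eqref{eq:fiber}, Proposition~\ref{prop:fibers} and $(*)$, the fiber $Y_b$ is canonical and birational to $R_a$ for every $b\in B$ with $\nu(\bar\mu(b))=\mu(a)$. This shows that $\mu(V)\subseteq M^\circ$, and it proves the first assertion of (1). The second follows by lifting the curve to $B$ and applying Lemma~\ref{lem:curves}.

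For (2), take $k$ sufficiently divisible. Then $\sR_k$ is the space of sections of a very ample line bundle on $M$, and those vanishing on $M\setminus M^\circ$ define an embedding $j:M^\circ\to\mathbb P^q$. Let $u_0,\dots,u_q$ be a basis of the latter space. Their pullbacks vanish on $D_\infty$, so by Lemma~\ref{lem:growth} the function $\sum|u_i|^2_h$ is bounded on $V$.

\begin{claim}\label{claim:derivative}
There is $C>0$ such that every holomorphic map $\gamma:\bD\to V$ satisfies
\[
\Big(\sum_i|u_i|_h^2(\gamma(0))\Big)\cdot\big|(j\circ\mu\circ\gamma)'(0)\big|^2_{\mathrm{FS}}\le C .
\]
\end{claim}

\noindent\emph{Proof of Claim~\ref{claim:derivative}.}
After a unitary change of basis, $u_1,\dots,u_q$ vanish at $\gamma(0)$. For $i\ge1$, the section $e_i:=\gamma^*u_i/t$ of $\gamma^*\lambda^k$ is then holomorphic. Its norm on $|t|=1/2$ is bounded independently of $\gamma$. By Corollary~\ref{cor:det} and the maximum principle, so is
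\[
|e_i|_h(0)=|u_0|_h(\gamma(0))\cdot\big|(\gamma^*u_i/\gamma^*u_0)'(0)\big| .
\]
Summing the squares gives the claim. \qed

\smallskip
Let $h_1$ be a continuous metric on $\sO_M(k)$. By Lemma~\ref{lem:growth}, $h^k$ dominates a positive multiple of $\mu^*h_1$. Consider the continuous Hermitian metric
\[
\omega_M:=\varepsilon\Big(\sum_i|u_i|^2_{h_1}\Big)\,j^*\omega_{\mathrm{FS}}
\]
on $M^\circ$. Apply Claim~\ref{claim:derivative} after composing with automorphisms of $\bD$. For small $\varepsilon>0$, it shows that $(\mu\circ\gamma)^*\omega_M$ is at most the Poincar\'e metric for every $\gamma$. Summing along chains of discs gives (2). Note that $\delta$ separates points, because $\omega_M$ locally dominates a positive multiple of $j^*\omega_{\mathrm{FS}}$.

For (3), let $u$ be a bounded section of $\lambda^{2k}$ with $\gamma^*u\not\equiv0$. By Corollary~\ref{cor:det} on the universal cover of $\bD^*$, the function
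\[
\log|\gamma^*u|^2_h-2kA\log(-\log|t|)
\]
is subharmonic on $\bD^*$. It is bounded above near $0$, so it extends subharmonically and has finite Riesz mass there. Hence $\gamma^*u$ has only finitely many zeros near $0$.

Choose $i$ with $\gamma^*u_i\not\equiv0$. For every $w\in\sR_k$ the section $u_iw$ is bounded, again by Lemma~\ref{lem:growth}. So each ratio $\gamma^*w/\gamma^*w'$, with $w,w'\in\sR_k$ and $\gamma^*w'\not\equiv0$, is constant or takes every value only finitely often near $0$. By Picard's theorem it is meromorphic at $0$. This proves (3). \qed

\subsection{Proof of Corollary~\ref{cor:main}}
The pseudo-distance $d_V$ vanishes along an entire curve, so $\mu$ is constant on it by (2). Together with (1), this gives the first two assertions.

In the last assertion, $a$ is isolated in its fiber of $\mu$. Choose a compact neighborhood $O$ of $a$ that contains neither $b$ nor another point of this fiber. The path traced by any chain of discs from $a$ to $b$ meets $\partial O$. Hence $d_V(a,b)\ge\delta(\mu(a),\mu(\partial O))>0$. \qed

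\subsection{Proof of Theorem~\ref{thm:main}}
By Matsusaka's big theorem, some power $\mathscr L$ of a relatively ample line bundle is very ample and has no higher cohomology on every fiber. Let $\widetilde V\to V$ be the frame bundle of $f_*\mathscr L$, and let $\tilde a,\tilde b$ be points over $a,b$. This bundle becomes trivial over every disc, and its fibers are connected with vanishing Kobayashi pseudo-distance. So $d_{\widetilde V}(\tilde a,\tilde b)=0$.

The frames define a holomorphic map from $\widetilde V$ to the open part of a Hilbert scheme that parametrizes smooth connected subvarieties. The Zariski closure of its image is irreducible. Let $V'$ be the normalization of this closure. Since $\widetilde V$ is a manifold, the map lifts to $V'$. The universal family over $V'$ satisfies the assumptions of Theorem~\ref{thm:moduli}, and the images of $\tilde a$ and $\tilde b$ are at Kobayashi distance zero in $V'$. By (2) they have the same image under $\mu$. By (1), $R_a$ and $R_b$ are birational. \qed

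\section{Appendix: background on rational quotients}

Both lemmas below are standard, see \cite[Sect.~IV.5]{Kol96}. We include the arguments in the form in which they were used.

\begin{lemma}\label{lem:descent}
Let $F$ and $R$ be smooth varieties, projective over a variety $T$. Let $\varphi:F\dashrightarrow R$ be a dominant map over $T$ with rationally connected general fiber. Then
\[
\varphi^*:H^0(R,\omega_R^m)\longrightarrow H^0\big(F,\Sym^m\Omega_F^{\dim R}\big)
\]
is an isomorphism.
\end{lemma}

\begin{proof}
We may assume that $\varphi$ is a morphism. On a general fiber $G$, the bundle $\Omega^1_F|_G$ is an extension of $\Omega^1_G$ by the trivial bundle $\varphi^*\Omega^1_R|_G$. No positive tensor power of $\Omega^1_G$ has a non-zero section. So every section on the right is the pullback of a rational $m$-canonical form on $R$.

By \cite{GHS03}, $\varphi$ has a section over a general curve in $R$. It is therefore smooth at some point over a general point of any given divisor of $R$. Hence the form has no poles.
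\end{proof}

\begin{lemma}\label{lem:mrc}
Let $f:U\to V$ be a smooth projective family of relative dimension $n$ over a normal quasi-projective variety. Then $r=\dim R_v$ is constant. There are an open set $U^0\subseteq U$ meeting every fiber, a variety $R^0$ smooth over $V$, and a smooth proper morphism $U^0\to R^0$ that restricts to an MRC fibration of every fiber. When $h^0(R_v,\omega_{R_v}^m)$ is constant, $N$ is continuous on the total space of $\sE$.
\end{lemma}

\begin{proof}
A general MRC fiber $G\subseteq U_v$ has trivial normal bundle and $H^1(G,\sO_G)=0$. So the relative Hilbert scheme is smooth over $V$ at $[G]$, and the universal family is \'etale over $U$ along $G$. Small deformations of $G$ are rationally connected. Hence the very general value $r$ satisfies $r\le\dim R_v$.

Conversely, specialization gives a rationally chain connected cycle of dimension $n-r$ through every point of $U_v$. Through a very general point, such a cycle lies in an MRC fiber. So $\dim R_v\le r$.

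It follows that all the points $[G]$ lie on the component of the relative Hilbert scheme that contains the MRC fibers of a very general fiber. Let $R^0$ be the open subset of this component that parametrizes smooth rationally connected subvarieties with trivial normal bundle. Its universal family is \'etale and birational over $U$, hence an open subset $U^0$.

Finally, let $\omega$ be a Fubini--Study form on $U$. By Fubini's theorem, $N(s)\int_G\omega^{n-r}$ is a universal multiple of $\int_{U_v}|s|_\omega^{2/m}\,\omega^n$. This integral is continuous in $s$, and $\int_G\omega^{n-r}$ is constant.
\end{proof}

\end{document}
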